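\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Prob}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Lamps}{\mathcal L}
\newcommand{\Rist}{\operatorname{Rist}}
\newcommand{\KL}{\operatorname{KL}}

\title{A growth gap of exponent $2/3$ for regular weakly branch automaton groups and for simple full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\begin{abstract}
The smallest Mealy automaton of intermediate growth has growth order $\exp(\sqrt n)$. It is an old question whether a group can have this growth order. We show that two of the main sources of groups of intermediate growth stay far above it. Every self-replicating, regular weakly branch group $G$ generated by a finite automaton satisfies
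\[
  \gamma_G(n)\ge\exp\bigl(n^{2/3-o(1)}\bigr).
\]
The bound $\exp(cn^{2/3})$ holds for every finitely generated simple alternating full group, and for every finitely generated irreducible linear group of infinite dimension that contains a non-trivial finitary transformation. These results follow from lower bounds on the entropy of random walks, in which the exponent $1/2$ is optimal.
\end{abstract}

\section{Introduction}

Bartholdi, Reznykov and Sushchansky~\cite{BRS} computed the growth of the smallest Mealy automaton of intermediate growth, $I_2$, and found its order to be $\exp(\sqrt n)$. The same function plays a special role for groups. Grigorchuk, who constructed the first groups of intermediate growth~\cite{Gr84}, proved that a finitely generated residually-$p$ group is either virtually nilpotent or grows at least like $\exp(\sqrt n)$; see~\cite{Gr89}, and~\cite{LM} for residually nilpotent groups. His Gap Conjecture predicts that every group of smaller growth is virtually nilpotent~\cite{Gr14,Gr26}. He also asked whether some group has growth order exactly $\exp(\sqrt n)$~\cite[Problem G2]{BMS}.

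The gap has since been established for other classes of groups, with exponents below $1/2$~\cite{Wi,EM,EMST}. Lower bounds with exponents above $1/2$ have required a close analysis of particular groups. For the first Grigorchuk group, Leonov~\cite{Le} and Bartholdi~\cite{Ba01} obtained the exponents $0.504$ and $0.5157$. Erschler and Zheng~\cite{EZ} then showed that the exponent $0.7674\ldots$ in the upper bound of~\cite{Ba98} is exact. The growth of certain wreath products over this group had been found by Bartholdi and Erschler~\cite{BE}.

In this paper we prove a lower bound with exponent $2/3$ for two large classes of groups. Theorem~\ref{th:automata} bounds the entropy of random walks on regular weakly branch automaton groups. Theorem~\ref{th:finitary} does the same for groups that contain a finitary linear transformation. Theorem~\ref{th:growth} and Corollary~\ref{cor:full} give the consequences for growth.

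There are several reasons to consider these classes. The first contains the classical automaton groups, such as the first Grigorchuk group, the Gupta--Sidki and Fabrykowski--Gupta groups and the Basilica group~\cite{BGS,Ne05}. We place no restriction on the alphabet, on the permutations that label the states, or on the activity of the automaton. The second class leads to the alternating full groups~\cite{Ne19}, among which Nekrashevych found the first simple groups of intermediate growth~\cite{Ne18}. For these groups an argument of Milnor~\cite{Mi} gives the bound $\exp(\sqrt n)$.

The proofs rest on one observation. The last position of a random walk carries a small amount of information about its first step, and this amount controls the effect of a conjugation on many subgroups \emph{simultaneously}. We combine this with known tools. The entropy inequalities go back to Kaimanovich and Vershik~\cite{KV}. The passage from entropy to growth is standard, see~\cite{CGP,Er}. The double commutator in Section~\ref{sec:descent} is the usual one from the theory of branch groups~\cite{BGS}. Section~\ref{sec:finitary} was suggested by the evolving sets of Morris and Peres~\cite{MP}. For permutational wreath products with finite lamp groups, the conclusion of Theorem~\ref{th:finitary} is known, and is obtained by counting the visited lamps; see for example~\cite{AV}.

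Finally, we should say what is not proved. The Gap Conjecture and the question about $\exp(\sqrt n)$ are not settled here for arbitrary groups, nor for arbitrary automaton groups. Our exponent is optimal for entropy, but we do not know whether $2/3$ is optimal for growth.

\section{Main results}

Let $G$ be a finitely generated group, and let $\gamma_G$ be its growth function. Throughout the paper, $\mu$ is a symmetric probability measure on $G$ whose support is a finite generating set, and $\mu(1)\ge1/2$. We write $H(n)$ for the entropy of the $n$-th convolution power of $\mu$. The letters $c$ and $C$ denote positive constants that do not depend on $n$. The remaining definitions are given in Section~\ref{sec:prelim}.

We consider the following two conditions.
\begin{itemize}
\item[(A)] $G$ is generated by a finite invertible Mealy automaton and is regular weakly branch over a subgroup $K$. Moreover, $G$ is self-replicating or $K$ is finitely generated.
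\item[(B)] $G$ acts linearly on a vector space $V$ over some field. For some $a\in G$ the subspace $V(a-1)$ is finite-dimensional and lies in no finite-dimensional $G$-invariant subspace.
\end{itemize}
Every regular branch automaton group satisfies (A). Every finitely generated irreducible linear group of infinite dimension that contains an element $a\ne1$ with $a-1$ of finite rank satisfies (B).

\begin{theorem}\label{th:automata}
Let $G$ satisfy \textup{(A)}, and suppose that $G$ is contracting or has subexponential growth. Then
\[
  H(n)\ge n^{1/2-o(1)}\qquad\text{as }n\to\infty .
\]
\end{theorem}

\begin{theorem}\label{th:finitary}
Let $G$ satisfy \textup{(B)}. Then $H(n)\ge c\sqrt n$ for all $n$.
\end{theorem}

The exponent $1/2$ cannot be increased in either theorem. The first Grigorchuk group satisfies $H(n)\le n^{1/2+o(1)}$, see~\cite{MB}, and the lamplighter group $(\mathbb Z/2)\wr\mathbb Z$ satisfies $H(n)\le C\sqrt n$.

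\begin{theorem}\label{th:growth}
\begin{enumerate}
\item If $G$ satisfies \textup{(A)}, then $\gamma_G(n)\ge\exp\bigl(n^{2/3-o(1)}\bigr)$ as $n\to\infty$.
\item If $G$ satisfies \textup{(B)}, then $\gamma_G(n)\ge\exp\bigl(cn^{2/3}\bigr)$ for all $n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:full}
A finitely generated group $G$ satisfies $\gamma_G(n)\ge\exp\bigl(cn^{2/3}\bigr)$ in each of the following cases.
\begin{enumerate}
\item Some element of $G$ has an abelian normal closure $N$, and $N\otimes_{\mathbb Z}\mathbb F$ is infinite-dimensional for some field $\mathbb F$.
\item $G$ is a group of homeomorphisms of a Cantor set which acts minimally and contains all its $3$-cycles, and some clopen set has an infinite orbit.
\end{enumerate}
The second case includes every finitely generated alternating full group of a minimal action on a Cantor set.
\end{corollary}

Thus the Gap Conjecture holds for all these groups, even with any exponent smaller than $2/3$ in place of $1/2$, and none of them has the growth order of $I_2$.

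\section{Preliminaries}\label{sec:prelim}

All actions are on the right. We put $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Logarithms are natural.

\subsection{Growth functions}

Let $S$ be the support of $\mu$, and put $p=\min_{s\in S}\mu(s)$. We denote by $|g|$ the word length of $g$ with respect to $S$.

\begin{definition}
The \emph{growth function} of $G$ is $\gamma_G(n)=\#\{g\in G:|g|\le n\}$. The growth is \emph{subexponential} if $\log\gamma_G(n)=o(n)$.
\end{definition}

The function $\gamma_G$ is submultiplicative. Hence either the growth is subexponential, or $\gamma_G(n)\ge e^{cn}$. The lower bounds of Theorem~\ref{th:growth} do not depend on the generating set, and they pass from a finitely generated subgroup to the whole group.

\subsection{Mealy automata and their groups}

Let $X$ be an alphabet of $q\ge2$ letters. The finite words over $X$ form a rooted tree, whose boundary $X^\omega$ consists of the infinite words. For an automorphism $g$ of the tree and a word $u$, the \emph{section} $g|_u$ is defined by $(uw)g=(ug)(w\,g|_u)$. It satisfies
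\[
  (gh)|_u=g|_u\,h|_{ug}.
\]
We denote by $u*g$ the automorphism that sends $uw$ to $u(wg)$ and fixes all words that do not begin with $u$.

A finite invertible Mealy automaton defines a finite set of automorphisms, one for each state, and this set is closed under taking sections. Let $G$ be the group that they generate, and let $\|g\|$ be the word length with respect to the states and their inverses. Then
\begin{equation}\label{eq:sections}
  \bigl\|g|_u\bigr\|\le\|g\|\qquad\text{for all }g\in G\text{ and all words }u.
\end{equation}

\begin{definition}[see \cite{BGS,Ne05}]
The group $G$ is called
\begin{itemize}
\item \emph{self-replicating}, if for all $x\in X$ and $g\in G$ there is $h\in G$ with $xh=x$ and $h|_x=g$;
\item \emph{contracting}, if there are $i_0$ and $C$ such that $\bigl\|g|_u\bigr\|\le\frac12\|g\|+C$ for all $g\in G$ and $u\in X^{i_0}$;
\item \emph{regular weakly branch} over a normal subgroup $K\ne1$, if $G$ is transitive on $X^j$ for every $j$, and $x*k\in K$ for all $x\in X$ and $k\in K$;
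\item \emph{regular branch}, if it is regular weakly branch over a subgroup of finite index.
\end{itemize}
The \emph{rigid stabilizer} $\Rist(u)$ consists of the elements of $G$ that fix every infinite word not beginning with $u$.
\end{definition}

\subsection{Full groups}

Let $G$ be a group of homeomorphisms of a Cantor set. Suppose that $U$ is clopen, that $g_1,g_2\in G$, and that $U$, $Ug_1$, $Ug_2$ are pairwise disjoint.

\begin{definition}[\cite{Ne19}]
The \emph{$3$-cycle} with data $(U,g_1,g_2)$ is the homeomorphism that agrees with $g_1$ on $U$, with $g_1^{-1}g_2$ on $Ug_1$, with $g_2^{-1}$ on $Ug_2$, and with the identity elsewhere. The \emph{alternating full group} of the action is the group generated by all $3$-cycles.
\end{definition}

The alternating full group of a minimal action is infinite and simple~\cite{Ne19}. It acts minimally and contains all of its own $3$-cycles.

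\subsection{Entropy}

We use the standard notation $H(\cdot\mid\cdot)$, $I(\cdot\,;\cdot\mid\cdot)$ and $\KL(\cdot\,\|\,\cdot)$ for entropy, mutual information and relative entropy. Let $P$ and $Q$ be two laws and let $\xi$ be a fair bit. Let $Y$ have law $P$ if $\xi=0$ and law $Q$ if $\xi=1$. The \emph{Jensen--Shannon divergence} is $D(P,Q)=I(\xi;Y)$. We apply $D$ also to random variables, meaning their laws.

The function $\sqrt D$ is a metric~\cite{ES}. By Pinsker's inequality, the total variation distance between $P$ and $Q$ is at most $\sqrt{2D(P,Q)}$. For every law $R$ we have $2D(P,Q)\le\KL(P\|R)+\KL(Q\|R)$.

\begin{lemma}\label{lem:count}
Let $Y_1,\dots,Y_N$ be random variables with finitely many values, defined on the same probability space, and let $\pi$ be a map. Suppose that
\begin{itemize}
\item the values $Y_1,\dots,Y_N$ are always pairwise distinct;
\item $\pi(Y_1)=\dots=\pi(Y_N)$;
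\item $D(Y_1,Y_i)\le1/32$ for all $i$.
\end{itemize}
Put $h=H(Y_1\mid\pi(Y_1))$. Then $N\le2e^{4h}$. If $N\ge2$, then $h\ge1/4$.
\end{lemma}

\begin{proof}
For every set $A$ we have $\Prob(Y_i\in A)\ge\Prob(Y_1\in A)-1/4$. Let $w(y)$ be the conditional probability that $Y_1=y$, given that $\pi(Y_1)=\pi(y)$. Then $h$ is the mean of $-\log w(Y_1)$.

Take $A=\{w\ge e^{-4h}\}$. Markov's inequality gives $\Prob(Y_1\in A)\ge3/4$. Each fibre of $\pi$ contains at most $e^{4h}$ points of $A$. Hence $N/2\le\sum_i\Prob(Y_i\in A)\le e^{4h}$.

Now let $N\ge2$ and take $A=\{w>1/2\}$. Each fibre contains at most one point of $A$, so $\Prob(Y_1\in A)+\Prob(Y_2\in A)\le1$. Therefore $\Prob(Y_1\in A)\le5/8$, and $h\ge\frac38\log2>\frac14$.
\end{proof}

\subsection{Random walks}

Let $Z_n$ be a product of $n$ independent elements with law $\mu$, so that $H(n)=H(Z_n)$. Let $\mathbf s$ be one more such element. We put
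\[
  \delta(n)=H(n+1)-H(n)=I(\mathbf s;\mathbf sZ_n)=I(\mathbf s;Z_n\mathbf s).
\]
By the data processing inequality, $\delta(n)$ does not increase with $n$; see~\cite{KV}. Hence
\begin{equation}\label{eq:concave}
  H(n)\ge n\,\delta(n).
\end{equation}

\begin{lemma}\label{lem:shift}
For every $g\in G$ we have $D(Z_n,gZ_n)\le|g|^2\delta(n)/(2p)$.
\end{lemma}

\begin{proof}
We have $\delta(n)=\sum_s\mu(s)\KL(sZ_n\|Z_{n+1})$. For $s\in S\setminus\{1\}$, keeping the terms indexed by $1$ and $s$ gives $2pD(Z_n,sZ_n)\le\delta(n)$. The general case follows, because $\sqrt D$ is a metric invariant under left translations.
\end{proof}

If $G$ acts on a set, we write $Pf(y)=\sum_s\mu(s)f(ys)$ and
\[
  \En(f)=\langle f,(1-P)f\rangle=\frac12\sum_y\sum_s\mu(s)\bigl(f(ys)-f(y)\bigr)^2 .
\]
Norms are taken with respect to counting measure. The operator $P$ is self-adjoint, and $0\le P\le1$ because $\mu(1)\ge1/2$.

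\begin{lemma}\label{lem:finite}
Let $G$ act transitively on a set of $d$ points. For all points $u,y$, all subsets $B$ and all $T\ge1$,
\[
  \Prob(uZ_T\in B)\le\frac{|B|}d+\sqrt d\,e^{-pT/d^2},
  \qquad
  \sum_{t<T}\Prob(uZ_t=y)\le\frac Td+\frac dp .
\]
\end{lemma}

\begin{proof}
Let $f$ have mean zero. Join a minimum point of $f$ to a maximum point by a simple path. The Cauchy--Schwarz inequality along this path gives
\begin{equation}\label{eq:path}
  f(y)^2\le(d/p)\,\En(f)\qquad\text{for every }y.
\end{equation}
Summing over $y$, we see that the non-zero eigenvalues $\lambda_i$ of $1-P$ are at least $p/d^2$. This gives the first inequality.

Let $\phi_i$ be corresponding orthonormal eigenfunctions, and fix $y$. For $f=\sum_i\phi_i(y)\phi_i/\lambda_i$, both $f(y)$ and $\En(f)$ equal $\sum_i\phi_i(y)^2/\lambda_i$. By~\eqref{eq:path} this number is at most $d/p$. The sum in the second inequality is at most $T/d+\sum_i|\phi_i(u)\phi_i(y)|/\lambda_i$, and Cauchy--Schwarz finishes the proof.
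\end{proof}

\section{Regular weakly branch groups}

In this section $G$ satisfies the hypotheses of Theorem~\ref{th:automata}. We fix $n\ge1$ and abbreviate
\[
  Z=Z_n,\qquad H=H(n),\qquad\delta=\delta(n).
\]
Our aim is to show that $\delta$ cannot be much smaller than $1/H$. If it were, we would find non-trivial elements that almost preserve the law of a suitable restriction of $Z$, in the rigid stabilizers of many more than $H$ vertices of one level. Each of these vertices would contribute a fixed amount to the entropy $H$.

\subsection{The cost of an element of a rigid stabilizer}

Independently at every vertex of the tree, order its $q$ children uniformly at random. We call this random structure $o$. It orders each level lexicographically, and its law is invariant under $G$.

For a word $u\in X^j$, let $F_u\subset X^\omega$ be the set of infinite words whose prefix of length $j$ equals $u$ or comes after $u$. Let $F'_u$ be the set of those whose prefix comes strictly after $u$. These sets depend on finitely many of the random choices.

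For $g\in G$ and $F\subset X^\omega$, we write $g[F]$ for the restriction of the map $g$ to $F$. The variables $o$, $Z$, $\mathbf s$ and the fair bit $\xi$ are taken to be independent.

\begin{definition}
The \emph{cost} of $k\in\Rist(u)$ at $u$ is
\[
  b(u,k)=I\bigl(\xi;(k^\xi Z)[F_u]\bigm|o\bigr)
  =D\bigl((o,Z[F_u]),\,(o,(kZ)[F_u])\bigr).
\]
We also put
\begin{align*}
  h(u)&=H\bigl(Z[F_u]\bigm|o\bigr)-H\bigl(Z[F'_u]\bigm|o\bigr),\\
  \varepsilon(u)&=I\bigl(\mathbf s;(\mathbf sZ)[F_u]\bigm|o\bigr)
     -I\bigl(\mathbf s;(\mathbf sZ)[F'_u]\bigm|o\bigr).
\end{align*}
\end{definition}

The numbers $h(u)$ and $\varepsilon(u)$ are non-negative, since $F'_u\subset F_u$. Fix $o$, and list the words of a level in order as $u_1,\dots,u_d$. Then $F_{u_1}=X^\omega$, $F'_{u_i}=F_{u_{i+1}}$ and $F'_{u_d}=\emptyset$. The sums over the level therefore telescope, and for every $j$
\begin{equation}\label{eq:sums}
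  \sum_{u\in X^j}h(u)=H,\qquad\sum_{u\in X^j}\varepsilon(u)=\delta .
\end{equation}

\begin{lemma}\label{lem:cost}
Let $k,k'\in\Rist(u)$.
\begin{enumerate}
\item $b(u,k^{-1})=b(u,k)$, and $\sqrt{b(u,kk')}\le\sqrt{b(u,k)}+\sqrt{b(u,k')}$.
\item If $k\in\Rist(uv)$, then $b(uv,k)\le b(u,k)$.
\item At most $2e^{4h(u)}$ elements of $\Rist(u)$ have cost at most $1/32$ at $u$. If one of them is non-trivial, then $h(u)\ge1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Rist(u)$ permutes $F_u$ faithfully and fixes $F'_u$ pointwise. So the rule $g[F_u]\mapsto(kg)[F_u]$ defines a free action of $\Rist(u)$ on the set of restrictions, and this action does not change $g[F'_u]$.

The first claim follows, because $\sqrt D$ is a metric invariant under bijections. The second is the data processing inequality, as $F_{uv}\subset F_u$. For the third, apply Lemma~\ref{lem:count} to the variables $(o,(kZ)[F_u])$, where $k$ runs over finitely many elements of cost at most $1/32$, beginning with $k=1$. Here we retain only the finite part of $o$ that determines $F_u$, and $\pi$ is restriction to $F'_u$.
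\end{proof}

The next inequality is the key to the proof. On a level with $d$ vertices, its error term has average $\delta/d$, by~\eqref{eq:sums}.

\begin{proposition}\label{prop:drift}
For every word $u$ and every $k\in\Rist(u)$,
\[
  \sum_{s\in S}\mu(s)\,b(us,k^s)\le b(u,k)+\varepsilon(u).
\]
\end{proposition}

\begin{proof}
Transporting $o$ by $s$ preserves its law. For the transported order, the set attached to $us$ is $F_us$. The restriction of $(k^s)^\xi Z$ to $F_us$ carries the same information as the restriction of $s(k^s)^\xi Z=k^\xi sZ$ to $F_u$. So the left-hand side equals $I(\xi;Y\mid\mathbf s,o)$, where $Y=(k^\xi\mathbf sZ)[F_u]$.

Fix $o$. Expanding $I(\xi,\mathbf s;Y)$ in two ways by the chain rule, we get
\[
  I(\xi;Y\mid\mathbf s)=I(\xi;Y)+I(\mathbf s;Y\mid\xi)-I(\mathbf s;Y).
\]
We estimate the three terms.

The elements $\mathbf sZ$ and $Z\mathbf s$ have the same law, and $(k^\xi Z\mathbf s)[F_u]$ is obtained from $(k^\xi Z)[F_u]$ by applying the independent element $\mathbf s$. Hence
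\[
  I(\xi;Y)\le I\bigl(\xi;(k^\xi Z)[F_u]\bigr).
\]
Given $\xi$, the variables $Y$ and $(\mathbf sZ)[F_u]$ determine each other. Hence
\[
  I(\mathbf s;Y\mid\xi)=I\bigl(\mathbf s;(\mathbf sZ)[F_u]\bigr).
\]
Finally, $Y$ determines $(\mathbf sZ)[F'_u]$, because $k$ fixes $F'_u$ pointwise. Hence
\[
  I(\mathbf s;Y)\ge I\bigl(\mathbf s;(\mathbf sZ)[F'_u]\bigr).
\]
It remains to average over $o$.
\end{proof}

\subsection{Loops with a prescribed section}

The group $K$ is not abelian: if $k\in K$ moves a word $v$, then $k$ does not commute with $v*k$. Choose $r,r'\in K$ with $z=[r,r']\ne1$. Fix an integer $m$ so large that $z$ moves a word of length $m$, and put
\[
  R=\{v*r,\ v*r',\ v*(rr'):v\in X^m\}\subset K .
\]
Until the end of this section, constants may depend on $m$.

\begin{lemma}\label{lem:loops}
There is a non-decreasing sequence $M_j\ge1$, with $\log M_j=o(j)$, that has the following property. For all $u\in X^j$ and $g\in R$ there are $s_1,\dots,s_\ell\in S$ such that
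\begin{enumerate}
\item the product $s_1\cdots s_\ell$ fixes $u$ and has section $g$ at $u$;
\item no word occurs more than $M_j$ times among the words $us_1\cdots s_i$, $0\le i<\ell$.
\end{enumerate}
In particular, $\ell\le M_jq^j$.
\end{lemma}

\begin{proof}
Put $L=G$ if $G$ is self-replicating, and $L=K$ otherwise. Let $A$ be a finite symmetric generating set of $L$ that contains $R$. For $x\in X$ and $a\in A$, choose a word $\sigma_x(a)$ over $A$ whose value fixes $x$ and has section $a$ at $x$. Extend $\sigma_x$ to words over $A$ by concatenation.

Let $u=x_1\cdots x_j$. Put $w_j=g$ and $w_{i-1}=\sigma_{x_i}(w_i)$. The value of $w_0$ fixes $u$ and has section $g$ there.

Let $\pi_0$ be a prefix of $w_0$. We can write successively $\pi_{i-1}=\sigma_{x_i}(\pi_i)\rho_i$, where $\pi_i$ is a prefix of $w_i$ and $\rho_i$ is a prefix of one of the finitely many words $\sigma_x(a)$. By induction,
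\[
  \pi_0|_{x_1\cdots x_i}=\pi_ie_i,
  \qquad\text{where }e_0=1\text{ and }e_i=(\rho_ie_{i-1})|_{x_i}.
\]
By~\eqref{eq:sections} we have $\|e_i\|\le\|e_{i-1}\|+C$. As $\pi_j$ has at most one letter, $\bigl\|\pi_0|_u\bigr\|\le C(j+1)$. If $G$ is contracting, then also $\|e_{i+i_0}\|\le\frac12\|e_i\|+C$, so $\bigl\|\pi_0|_u\bigr\|$ is bounded independently of $j$.

Replace each letter of $A$ in $w_0$ by a fixed word over $S$ that represents it. The bounds on the sections of prefixes change by an additive constant. Thus these sections lie in a ball $B_j$, of radius $O(j)$ in general and of bounded radius in the contracting case. Under either hypothesis of Theorem~\ref{th:automata}, the numbers $M_j=|B_j|$ satisfy $\log M_j=o(j)$.

The group $G$ acts on $X^j\times G$ by $(y,f)s=(ys,f\,s|_y)$. Our word describes a path from $(u,1)$ to $(u,g)$ inside $X^j\times B_j$. Erase closed subpaths until the path is simple. The labels of the resulting path have both required properties.
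\end{proof}

\subsection{Passing to a deeper level}\label{sec:descent}

Let $\Lamps_j$ be the set of pairs $(u,k)$ such that $u\in X^j$, $k\in\Rist(u)$, and $k$ moves a word of length $j+m$. It contains the pairs $(u,u*z)$. The group $G$ acts on $\Lamps_j$ by $(u,k)g=(ug,k^g)$. Put
\[
  \beta_j=\inf\{b(u,k):(u,k)\in\Lamps_j\},\qquad
  \Omega_j(\eta)=\{(u,k)\in\Lamps_j:b(u,k)\le\eta\}.
\]
By Lemma~\ref{lem:cost}, the set $\Omega_j(\eta)$ is finite when $\eta\le1/32$. In this subsection $j$ is fixed, and we write
\[
  d=q^j,\qquad\lambda=\frac p{6q^mM_j^2d^2}.
\]

\begin{lemma}\label{lem:eigenvalue}
Suppose that $0<\eta\le1/32$ and $16\eta<\beta_{j+m}$. Then $\En(f)\ge\lambda\|f\|_2^2$ for every function $f$ on $\Lamps_j$ that is supported in $\Omega_j(\eta)$.
\end{lemma}

\begin{proof}
For $u\in X^j$ and $g\in R$, let $t_{u,g}$ be the product given by Lemma~\ref{lem:loops}. On $\Rist(u)$, conjugation by $t_{u,g}$ coincides with conjugation by $u*g$. We claim that every $(u,k)\in\Omega_j(\eta)$ is moved out of $\Omega_j(\eta)$ by some $t_{u,g}$.

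Choose $v\in X^m$ such that $k$ moves $uv$, and put $a=uv*r$ and $a'=uv*r'$. We have $[k,a]=(a^{-1})^ka$. The first factor lies in $\Rist((uv)k)$, so it commutes with $a$ and $a'$. Therefore
\[
  uv*z=[a,a']=[[k,a],a']=(k^a)^{-1}\,k\,(k^{a'})^{-1}\,k^{aa'}.
\]
If the claim failed, each of $k$, $k^a$, $k^{a'}$, $k^{aa'}$ would have cost at most $\eta$ at $u$. Lemma~\ref{lem:cost} would then give
\[
  \beta_{j+m}\le b(uv,uv*z)\le b(u,uv*z)\le16\eta,
\]
contrary to the hypothesis. This proves the claim.

For $y\in X^j$ put $e(y)=\sum_{s\in S}\sum_k\bigl(f(ys,k^s)-f(y,k)\bigr)^2$. Then $\sum_ye(y)\le2\En(f)/p$. Write $t_{u,g}=s_1\cdots s_\ell$ as in Lemma~\ref{lem:loops}. Each element of $G$ maps the pairs over one word bijectively to the pairs over its image. So the Cauchy--Schwarz inequality gives
\[
  \sum_k\bigl(f(u,k)-f(u,k^{t_{u,g}})\bigr)^2
  \le\ell\sum_{i<\ell}e(us_1\cdots s_i)
  \le M_j^2d\cdot\frac{2\En(f)}p .
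\]
By the claim, the sum of the left-hand sides over $g\in R$ is at least $\sum_kf(u,k)^2$. Summing also over $u$, and using $|R|\le3q^m$, we obtain the lemma.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $0<\eta\le1/32$. Suppose that $16\eta<\beta_{j+m}$, or that $d>16H$. Then
\[
  \eta\le2\beta_j+CM_j^2\bigl(H+d\log(16d)\bigr)\delta,
\]
where $C$ depends only on $p$, $q$ and $m$.
\end{proposition}

\begin{proof}
Start the random walk $(u_t,k_t)$ driven by $\mu$ at an arbitrary point $(u_0,k_0)$ of $\Lamps_j$. Let $\tau\ge0$ be the first time at which it is outside $\Omega=\Omega_j(\eta)$. Put
\[
  T=\Bigl\lceil\lambda^{-1}\bigl(8H/d+\log(16d)\bigr)\Bigr\rceil .
\]
We first show that $\Prob(\tau>T)\le1/2$.

Call $y\in X^j$ \emph{heavy} if $h(y)>4H/d$, and \emph{light} otherwise. By~\eqref{eq:sums}, at most $d/4$ words are heavy. Since $\lambda\le p/d^2$, Lemma~\ref{lem:finite} shows that $u_T$ is heavy with probability at most $1/4+1/16$.

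Consider the event that $\tau>T$ and $u_T$ is light. If $d>16H$, then light words satisfy $h(y)<1/4$. By Lemma~\ref{lem:cost}, no point of $\Omega$ lies over such a word, and the event is empty.

Otherwise Lemma~\ref{lem:eigenvalue} applies. The transition operator of the walk killed outside $\Omega$ is non-negative and has norm at most $1-\lambda$. Hence the distribution of the killed walk at time $T$ has $\ell^2$-norm at most $e^{-\lambda T}$. By Lemma~\ref{lem:cost}, at most $2de^{16H/d}$ points of $\Omega$ lie over light words. So the event has probability at most
\[
  \sqrt{2d}\;e^{8H/d}e^{-\lambda T}\le\frac{\sqrt{2d}}{16d}<\frac18 .
\]
In both cases $\Prob(\tau>T)\le1/2$.

The cost is non-negative, and it exceeds $\eta$ at time $\tau$. We stop the walk at time $\min(\tau,T)$ and apply Proposition~\ref{prop:drift} at each step. As $\varepsilon\ge0$, this gives
\[
  \frac\eta2\le b(u_0,k_0)+\sum_{t<T}\Exp\,\varepsilon(u_t)
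  \le b(u_0,k_0)+\Bigl(\frac Td+\frac dp\Bigr)\delta .
\]
The second inequality follows from Lemma~\ref{lem:finite} and~\eqref{eq:sums}. Now substitute the values of $T$ and $\lambda$, and take the infimum over $(u_0,k_0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:automata}}

\begin{proof}[Proof of Theorem~\ref{th:automata}]
Let $J$ be the least non-negative multiple of $m$ such that $N=q^J$ exceeds $16H$. Then $N\le q^m(16H+1)$. Put
\[
  \Theta=CM_J^2\,N\log(16N)\,\delta,\qquad\beta'_j=\min(\beta_j,1/2),
\]
where $C$ is a sufficiently large constant.

At the root we have $F_u=X^\omega$, so Lemma~\ref{lem:shift} gives $\beta_0\le|z|^2\delta/(2p)\le\Theta$. For $j<J$, we apply Proposition~\ref{prop:descent} to all positive $\eta<\beta'_{j+m}/16$. For $j=J$, we apply it to $\eta=1/32$. We obtain
\[
  \beta'_{j+m}\le32(\beta'_j+\Theta)\quad(j<J),
  \qquad\tfrac12\le32(\beta'_J+\Theta).
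\]
Here $\beta_j$ may be replaced by $\beta'_j$ on the right, since both inequalities are trivial when $\beta_j>1/2$.

By induction $\beta'_{im}\le64^i\Theta$ for $im\le J$, and therefore $\frac12\le64^{J/m+1}\Theta$. Since $q\ge2$, we have $64^{J/m}\le N^{6/m}$. Since $\log M_J=o(J)$, we have $M_J^2\log(16N)\le CN^{1/m}$. It follows that $CN^{1+7/m}\delta\ge1$. Thus
\[
  \delta(n)\ge c\,\bigl(H(n)+1\bigr)^{-1-7/m}\qquad\text{for all }n\ge1 .
\]
Together with~\eqref{eq:concave}, this gives $(H(n)+1)^{2+7/m}\ge cn$. The integer $m$ can be taken arbitrarily large, so the theorem is proved.
\end{proof}

\section{Finitary transformations}\label{sec:finitary}

In this section $G$ satisfies (B). Again we fix $n\ge1$ and write $Z$, $H$, $\delta$ for $Z_n$, $H(n)$, $\delta(n)$. Put $A=V(a-1)$ and $\rho=\dim A\ge1$.

\subsection{The entropy attached to a subspace}

For a finite-dimensional subspace $E$ of $V$, put
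\[
  W_E=\{g\in G:V(g-1)\subset E\}.
\]
This is a subgroup, because $gh-1=g(h-1)+(g-1)$ and $g^{-1}-1=-g^{-1}(g-1)$. It increases with $E$, and
\[
  W_{E\cap E'}=W_E\cap W_{E'},\qquad W_{Es}=s^{-1}W_Es .
\]
We regard the coset $W_EZ$ as a random variable, and define
\[
  \psi(E)=H(Z)-H(W_EZ)\in[0,H].
\]

\begin{lemma}\label{lem:psi}
Let $E$ and $E'$ be finite-dimensional subspaces of $V$.
\begin{enumerate}
\item $\psi(E)+\psi(E')\le\psi(E\cap E')+\psi(E+E')$.
\item $\sum_s\mu(s)\psi(Es)\ge\psi(E)-\delta$.
\item If $\delta\le p/(16|a|^2)$ and $A\not\subset E$, then $\psi(E+A)\ge\psi(E)+1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(W_EZ,W_{E'}Z)$ determines $W_{E\cap E'}Z$, and each member of the pair determines $W_{E+E'}Z$. The first claim is therefore the submodularity of entropy.

For a fixed $s$ we have $H(W_{Es}Z)=H(W_EsZ)$. Hence
\[
  \sum_s\mu(s)H(W_{Es}Z)=H(W_E\mathbf sZ\mid\mathbf s)
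  \le H(W_E\mathbf sZ)=H(W_EZ\mathbf s).
\]
Right multiplication permutes the cosets of $W_E$, so
\[
  H(W_EZ\mathbf s)-H(W_EZ)=I(\mathbf s;W_EZ\mathbf s)\le I(\mathbf s;Z\mathbf s)=\delta .
\]
This proves the second claim.

In the third claim, $a$ belongs to $W_{E+A}$ but not to $W_E$. The cosets $W_EZ$ and $W_EaZ$ are therefore distinct and lie in the same coset of $W_{E+A}$. By Lemma~\ref{lem:shift}, their divergence is at most $1/32$. Lemma~\ref{lem:count} gives
\[
  \psi(E+A)-\psi(E)=H(W_EZ\mid W_{E+A}Z)\ge1/4 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th:finitary}}

\begin{proof}[Proof of Theorem~\ref{th:finitary}]
We show that
\begin{equation}\label{eq:finitary}
  \delta\ge\min\Bigl(\frac p{16|a|^2},\ p\kappa\Bigr),
  \qquad\text{where }\kappa=\frac1{576\rho^2(H+1)}.
\end{equation}
We may assume that $\delta\le p/(16|a|^2)$. Consider the concave function
\[
  \varphi(x)=(H+1)\log\Bigl(1+\frac x{8\rho(H+1)}\Bigr),\qquad x\ge0,\]
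and put $\Phi(E)=\psi(E)-\varphi(\dim E)$. Let $\Phi^*$ be the supremum of $\Phi$ over all finite-dimensional subspaces; then $0\le\Phi^*\le H$. Let $0<\epsilon<1/8$, choose $E$ with $\Phi(E)\ge\Phi^*-\epsilon$, and put $j=\dim E$.

Since $\varphi'\le1/(8\rho)$, adding $A$ to $E$ increases $\varphi(\dim E)$ by at most $1/8$. If $A\not\subset E$, the third part of Lemma~\ref{lem:psi} would give $\Phi(E+A)\ge\Phi(E)+1/8>\Phi^*$. Hence $A\subset E$. By (B), the subspace $E$ is not invariant, so $Es_0\ne E$ for some $s_0\in S$. The subspaces $E\cap Es_0$ and $E+Es_0$ have dimensions $j-i$ and $j+i$, for some $i\ge1$.

From $\Phi(E)\ge-\epsilon$ we get $\varphi(j)\le H+1$. So the argument of the logarithm in $\varphi$ is at most $e+1/8<3$ on the interval $[j-1,j+1]$, and $-\varphi''\ge\kappa$ there. By concavity,
\[
  2\varphi(j)-\varphi(j-i)-\varphi(j+i)\ge2\varphi(j)-\varphi(j-1)-\varphi(j+1)\ge\kappa .
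\]
The first part of Lemma~\ref{lem:psi} now gives
\[
  \Phi(E)+\Phi(Es_0)\le\Phi(E\cap Es_0)+\Phi(E+Es_0)-\kappa\le2\Phi^*-\kappa .
\]
Thus $\Phi(Es_0)\le\Phi^*+\epsilon-\kappa$, while $\Phi(Es)\le\Phi^*$ for all other $s$. The subspaces $Es$ all have dimension $j$, so the second part of the lemma yields
\[
  \Phi^*-\epsilon-\delta\le\sum_s\mu(s)\Phi(Es)\le\Phi^*+\epsilon-p\kappa .
\]
Letting $\epsilon$ tend to $0$, we obtain~\eqref{eq:finitary}.

By~\eqref{eq:finitary} and~\eqref{eq:concave}, we have $H(n)(H(n)+1)\ge cn$. Since $H(n)\ge H(1)>0$, the theorem follows.
\end{proof}

\section{Growth functions}

We now convert the entropy estimates into estimates for the growth function.

\subsection{From entropy to growth}

We use the following inequality of Varopoulos and Carne.

\begin{theorem}[\cite{Va,Ca}]\label{th:carne}
For all $g\in G$ and $n\ge1$ we have
\[
  \Prob(Z_n=g)\le2\exp\bigl(-|g|^2/(2n)\bigr).
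\]
\end{theorem}

The next lemma is a version of a known argument~\cite{CGP,Er}. We include the proof because we need the conclusion at every radius.

\begin{lemma}\label{lem:growth}
Let $\theta>0$. If $H(n)\ge cn^\theta$ for all $n$, then there is $c'>0$ such that $\log\gamma_G(r)\ge c'r^{2\theta/(1+\theta)}$ for all $r$.
\end{lemma}

\begin{proof}
Fix $r\ge1$ and put $L=\log\gamma_G(r)$. The group $G$ is infinite, so
\[
  \log(r+1)\le L\le r\log|S| .
\]
Taking logarithms in Theorem~\ref{th:carne} and averaging, we get $\Exp|Z_n|^2\le2n(H(n)+1)$. Submultiplicativity gives $\log\gamma_G(\ell)\le(1+\ell/r)L$ for all $\ell$. Conditioning on $|Z_n|$, we find
\begin{align*}
  H(n)&\le\log(n+1)+L+\frac Lr\sqrt{2n(H(n)+1)}\\
      &\le\log(n+1)+L+\frac{nL^2}{r^2}+\frac{H(n)+1}2 .
\end{align*}
Choose $n=\lceil r^2/L\rceil$. Then $\log(n+1)$ and $nL^2/r^2$ are both at most $CL$, with $C$ independent of $r$. Hence $c(r^2/L)^\theta\le H(n)\le CL$, which is the required bound.
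\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:growth}]
Suppose that $G$ satisfies (A). If $G$ has exponential growth, there is nothing to prove. Otherwise, Theorem~\ref{th:automata} allows us to apply Lemma~\ref{lem:growth} with any $\theta<1/2$, and $2\theta/(1+\theta)$ tends to $2/3$ as $\theta$ tends to $1/2$.

If $G$ satisfies (B), then Theorem~\ref{th:finitary} allows us to take $\theta=1/2$.
\end{proof}

\subsection{Abelian normal subgroups and full groups}

\begin{proof}[Proof of Corollary~\ref{cor:full}]
\emph{First case.} Put $Q=G/N$. The Kaloujnine--Krasner embedding of $G$ into the unrestricted wreath product $N^Q\rtimes Q$ gives an affine action of $G$ on the vector space $M=(N\otimes\mathbb F)^Q$. An element $g\in N$ acts as the translation by a vector $\tau(g)$, whose coordinate at $1\in Q$ is $g\otimes1$.

Extend this to a linear action on $V=\mathbb F\oplus M$, in which $\{1\}\times M$ is the given affine space. Then $V(g-1)=\mathbb F\tau(g)$ for $g\in N$. Let $a$ be an element with normal closure $N$. An invariant subspace that contains $\tau(a)$ contains $\tau(N)$, so it maps onto $N\otimes\mathbb F$ and has infinite dimension. Thus (B) holds, and Theorem~\ref{th:growth} applies.

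\medskip
\emph{Second case.} Let $\mathcal C$ be the Cantor set. By minimality, each orbit meets each non-empty open set in infinitely many points. Choose a non-empty clopen set $U$ and $g_1,g_2\in G$ such that $U$, $Ug_1$, $Ug_2$ are pairwise disjoint. We first construct a finitely generated subgroup $Q$, supported in $U$, under which some clopen subset of $U$ has an infinite orbit.

By minimality and compactness, there are a finite clopen partition $\mathcal C=\bigsqcup_iC_i$ and elements $t_i\in G$ with $C_it_i\subset U$. For indices $i,j$ and $s\in S$, put
\[
  D_{ijs}=(C_i\cap C_js^{-1})t_i\subset U,\qquad f_{ijs}=t_i^{-1}st_j .
\]
The element $f=f_{ijs}$ maps $D_{ijs}$ into $C_jt_j\subset U$.

Near any point $x\in D_{ijs}$, the map $f$ agrees with an element of $G$ supported in $U$. Indeed, if $xf\ne x$, we take a $3$-cycle on small neighbourhoods of $x$, of $xf$, and of a third point of the orbit in $U$. If $xf=x$, we write $f=f'f''$ with $xf'\in U\setminus\{x\}$, and take a product of two such $3$-cycles. By compactness, each $D_{ijs}$ splits into finitely many clopen \emph{pieces}, on each of which $f_{ijs}$ agrees with one element of $G$ supported in $U$. Let $Q$ be generated by these finitely many elements.

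Suppose that every clopen subset of $U$ has a finite $Q$-orbit, and let $O\subset\mathcal C$ be clopen. Then $U$ has a finite $Q$-invariant clopen partition $\mathcal P$ such that all the pieces, and all the sets $(O\cap C_i)t_i$, are unions of its parts. The sets
\[
  Bt_i^{-1},\qquad B\in\mathcal P,\quad B\subset C_it_i,
\]
form a finite partition of $\mathcal C$, and $O$ is a union of some of them. This partition is invariant under every $s\in S$. Indeed, such a part $B$ lies in a piece of some $D_{ijs}$, so $Bf_{ijs}\in\mathcal P$, and $Bt_i^{-1}s=(Bf_{ijs})t_j^{-1}$. Hence $O$ has a finite $G$-orbit. As $O$ was arbitrary, this contradicts the hypothesis.

So some clopen $U_0\subset U$ has an infinite $Q$-orbit. Let $a$ be the $3$-cycle with data $(U_0,g_1,g_2)$. Let $G_0$ be the subgroup generated by $a$ and by the diagonal copy $\{f\,f^{g_1}f^{g_2}:f\in Q\}$ of $Q$. It is finitely generated.

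Identify $U\cup Ug_1\cup Ug_2$ with $U\times\mathbb Z/3$. The copy of $Q$ acts on the first coordinate, and $a$ adds the indicator function of $U_0$ to the second. The conjugates of $a$ in $G_0$ add the indicator functions of the sets $U_0f$ with $f\in Q$. They generate an infinite elementary abelian $3$-group. The first case therefore applies to $G_0$, and the lower bound passes to $G$.

Finally, an alternating full group of a minimal action is infinite and simple, so each of its finite orbits on clopen sets is a single set. By minimality, a proper non-empty clopen set is not invariant, and hence has an infinite orbit. The second case applies to such a group whenever it is finitely generated.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} G.~Amir and B.~Vir\'ag, \emph{Speed exponents of random walks on groups}, Int. Math. Res. Not. (2017), 2567--2598.

\bibitem{Ba98} L.~Bartholdi, \emph{The growth of Grigorchuk's torsion group}, Int. Math. Res. Not. (1998), 1049--1054.

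\bibitem{Ba01} L.~Bartholdi, \emph{Lower bounds on the growth of a group acting on the binary rooted tree}, Internat. J. Algebra Comput. \textbf{11} (2001), 73--88.

\bibitem{BE} L.~Bartholdi and A.~Erschler, \emph{Growth of permutational extensions}, Invent. Math. \textbf{189} (2012), 431--455.

\bibitem{BGS} L.~Bartholdi, R.~I. Grigorchuk and Z.~\v Suni\'c, \emph{Branch groups}, Handbook of Algebra, vol.~3, North-Holland, 2003, 989--1112.

\bibitem{BRS} L.~Bartholdi, I.~I. Reznykov and V.~I. Sushchansky, \emph{The smallest Mealy automaton of intermediate growth}, J. Algebra \textbf{295} (2006), 387--414.

\bibitem{BMS} G.~Baumslag, A.~G. Myasnikov and V.~Shpilrain, \emph{Open problems in combinatorial and geometric group theory}, online list, section ``Growth''.

\bibitem{Ca} T.~K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. \textbf{109} (1985), 399--405.

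\bibitem{CGP} T.~Coulhon, A.~Grigor'yan and C.~Pittet, \emph{A geometric approach to on-diagonal heat kernel lower bounds on groups}, Ann. Inst. Fourier \textbf{51} (2001), 1763--1827.

\bibitem{EM} S.~Eberhard and E.~Maini, \emph{The growth of residually soluble groups}, preprint, 2025.

\bibitem{EMST} S.~Eberhard, E.~Maini, L.~Sabatini and G.~Tracey, \emph{Diameter bounds for arbitrary finite groups and applications}, arXiv:2604.15303.

\bibitem{ES} D.~M. Endres and J.~E. Schindelin, \emph{A new metric for probability distributions}, IEEE Trans. Inform. Theory \textbf{49} (2003), 1858--1860.

\bibitem{Er} A.~Erschler, \emph{On drift and entropy growth for random walks on groups}, Ann. Probab. \textbf{31} (2003), 1193--1204.

\bibitem{EZ} A.~Erschler and T.~Zheng, \emph{Growth of periodic Grigorchuk groups}, Invent. Math. \textbf{219} (2020), 1069--1155.

\bibitem{Gr84} R.~I. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984), 939--985.

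\bibitem{Gr89} R.~I. Grigorchuk, \emph{On the Hilbert--Poincar\'e series of graded algebras that are associated with groups}, Mat. Sb. \textbf{180} (1989), 207--225.

\bibitem{Gr14} R.~I. Grigorchuk, \emph{On the gap conjecture concerning group growth}, Bull. Math. Sci. \textbf{4} (2014), 113--128.

\bibitem{Gr26} R.~I. Grigorchuk, \emph{On the reduction of GAP Conjecture to certain classes of groups and around}, arXiv:2611.16279.

\bibitem{KV} V.~A. Kaimanovich and A.~M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem{Le} Yu.~G. Leonov, \emph{On a lower bound for the growth of a $3$-generator $2$-group}, Mat. Sb. \textbf{192} (2001), no.~11, 77--92.

\bibitem{LM} A.~Lubotzky and A.~Mann, \emph{On groups of polynomial subgroup growth}, Invent. Math. \textbf{104} (1991), 521--533.

\bibitem{MB} N.~Matte Bon, \emph{Topological full groups of minimal subshifts with subgroups of intermediate growth}, J. Mod. Dyn. \textbf{9} (2015), 67--80; and \emph{Subshifts with slow complexity and simple groups with the Liouville property}, Geom. Funct. Anal. \textbf{24} (2014), 1637--1659.

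\bibitem{Mi} J.~Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. \textbf{2} (1968), 447--449.

\bibitem{MP} B.~Morris and Y.~Peres, \emph{Evolving sets, mixing and heat kernel bounds}, Probab. Theory Related Fields \textbf{133} (2005), 245--266.

\bibitem{Ne05} V.~Nekrashevych, \emph{Self-similar groups}, Math. Surveys Monogr., vol.~117, Amer. Math. Soc., 2005.

\bibitem{Ne18} V.~Nekrashevych, \emph{Palindromic subshifts and simple periodic groups of intermediate growth}, Ann. of Math. \textbf{187} (2018), 667--719.

\bibitem{Ne19} V.~Nekrashevych, \emph{Simple groups of dynamical origin}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 707--732.

\bibitem{Va} N.~Th. Varopoulos, \emph{Long range estimates for Markov chains}, Bull. Sci. Math. \textbf{109} (1985), 225--252.

\bibitem{Wi} J.~S. Wilson, \emph{The gap in the growth of residually soluble groups}, Bull. Lond. Math. Soc. \textbf{43} (2011), 576--582.

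\end{thebibliography}

\end{document}
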